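\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,times}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathcal C}
\newcommand{\K}{\mathcal K}
\newcommand{\FO}{\mathrm{FO}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\size}[1]{\lVert #1\rVert}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\hi}{\mathrm{hi}}
\newcommand{\md}{\mathrm{mid}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\title{Deciding first-order properties of nowhere dense metric graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Grohe, Kreutzer and Siebertz proved that first-order properties can be decided in almost linear time on nowhere dense classes of graphs. This theorem and its successors do not apply to graphs with edge lengths. Once formulas may compare distances with a threshold, the problem is W[1]-hard even on planar graphs.

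We show that tractability returns if the comparisons may err by an arbitrarily small amount. Call a class of graphs with edge lengths \emph{nowhere dense} if it does not contain arbitrarily large fat clique minors of bounded diameter. On every such class, first-order formulas with distance atoms can be evaluated in almost linear time, up to any fixed error in the distances. This contains the theorem for unweighted graphs. It also covers all classes with an excluded minor under arbitrary edge lengths, where the thresholds may be part of the input and the error is a factor $1+\delta$. The condition is necessary: if the fat minors exist and can be constructed in polynomial time, the approximate problem is AW$[*]$-hard.

For the proof we develop a splitter game and sparse neighbourhood covers in which small balls take the place of vertices. On the logical side, we prove a locality theorem under which rounding errors do not accumulate.
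\end{abstract}

\section{Introduction}

An algorithmic meta theorem gives one algorithm for all problems definable in some logic, on all inputs from some class. The model for such results is Courcelle's theorem on graphs of bounded tree-width~\cite{Cou}. For first-order logic, work on bounded degree~\cite{See}, planar graphs and excluded minors~\cite{FrG,FlG}, and bounded expansion~\cite{DKT} led to the theorem of Grohe, Kreutzer and Siebertz~\cite{GKS}: on a nowhere dense class, every first-order property can be decided in time $O(n^{1+\epsilon})$. Their question about classes closed under induced subgraphs has recently been answered by Dreier, M\"ahlmann and Toru\'nczyk~\cite{DMT}, who proved fixed-parameter tractability on all monadically dependent classes.

All these theorems treat a graph as an adjacency relation. But the graphs that arise in clustering, facility location and network design have edge lengths, and the questions asked about them concern distances. Many of these questions are first-order once we admit atoms $\dist(x,y)\le\tau$. For example, the $k$-centre problem asks whether
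\[
\exists x_1\ldots\exists x_k\,\forall y\,\bigvee_{i\le k}\dist(x_i,y)\le\tau .
\]
A path of length $\tau$ may have any number of edges, so these atoms are not first-order definable from adjacency. They also destroy tractability: $k$-centre is W[1]-hard on planar graphs with edge lengths~\cite{FM}. On the other hand, $k$-centre and several other clustering problems have parameterized approximation schemes on planar graphs and on graphs with an excluded minor~\cite{FKS,Abb,BP}. It is natural to ask whether a meta theorem lies behind such results, and how far it extends.

In this paper we answer both questions. We write $\FO^+$ for first-order logic with distance atoms. The \emph{$\delta$-relaxation} $\phi^\delta$ of a formula in negation normal form replaces $\dist(x,y)\le\tau$ by $\dist(x,y)\le\tau+\delta$ and $\dist(x,y)>\tau$ by $\dist(x,y)>\tau-\delta$. A \emph{metric graph} is a graph with edge lengths. We call a class of metric graphs \emph{nowhere dense} if, for all $\alpha,r>0$, it excludes some clique as an $\alpha$-fat minor whose parts have diameter at most $r$. Fat minors are a basic notion of coarse graph theory~\cite{GP}; the definition is in Section~\ref{sec:nd}. We write $\size G$ for the number of vertices and edges of $G$, and $\phi(G)$ for the set of vertices satisfying $\phi(x)$.

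\begin{theorem}\label{thm:main}
Let $\C$ be a nowhere dense class of metric graphs, let $\phi(x)\in\FO^+$, and let $\delta,\epsilon>0$. Given a vertex-coloured graph $G$ from $\C$, one can compute in time $O(\size G^{1+\epsilon})$ a set $Q$ with
\[
\phi(G)\subseteq Q\subseteq\phi^\delta(G).
\]
\end{theorem}

If all edges have length $1$, our notion of nowhere density is the usual one. Adjacency is then expressed by $x\ne y\wedge\dist(x,y)\le3/2$, and for $\delta=1/4$ the relaxation changes nothing. Thus Theorem~\ref{thm:main} contains the theorem of~\cite{GKS}. It also applies to graphs with an excluded minor under arbitrary edge lengths, to metric graphs of bounded doubling dimension, and, at large scales, to all graphs excluding a fat minor or an induced minor.

The first two of these classes are closed under multiplying all lengths by a constant. For such classes the thresholds need not be fixed, and they may differ by any number of orders of magnitude. Let $\phi^{\times\delta}$ be defined like $\phi^\delta$, with $(1\pm\delta)\tau$ in place of $\tau\pm\delta$.

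\begin{theorem}\label{thm:scalefree}
Let $\C$ be nowhere dense and closed under scaling. Then one can compute a set $Q$ with $\phi(G)\subseteq Q\subseteq\phi^{\times\delta}(G)$ in time $O(\size G^{1+\epsilon})$, where the thresholds of $\phi$ are part of the input and the hidden constant does not depend on them.
\end{theorem}

By binary search, this gives a parameterized approximation scheme for the optimal radius in every problem defined by a sentence whose distance atoms all have the form $\dist\le\tau$, or all have the form $\dist>\tau$. Examples are $k$-centre, $k$-supplier and max-min dispersion. The sentence may have any number of quantifier alternations.

Nowhere density is the right condition. We call $\C$ \emph{constructively somewhere dense} if, for some $\alpha$ and $r$, a member of $\C$ with a fat $K_t$-minor as above can be computed in time polynomial in $t$.

\begin{theorem}\label{thm:hard}
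If $\C$ is constructively somewhere dense, then for some $\delta>0$ it is AW$[*]$-hard, with parameter $\phi$, to distinguish $G\models\phi$ from $G\not\models\phi^\delta$ on coloured graphs from $\C$.
\end{theorem}

In particular, consider all assignments of lengths to the graphs of a class closed under topological minors. Unless $\mathrm{FPT}=\mathrm{AW}[*]$, the approximate problem is tractable exactly if the class excludes a minor (Corollary~\ref{cor:dichotomy}).

The closest earlier work is by Bourneuf and Pilipczuk~\cite{BP}, who introduced metric versions of weak colouring numbers and uniform quasi-wideness and bounded them for graphs with an excluded minor. The statement of our Theorem~\ref{thm:cells} is modelled on their weak colouring numbers. Our hypothesis is much weaker than an excluded minor. It is not inherited by subgraphs, and a class excluding a fat minor need not be quasi-isometric to one excluding the same minor~\cite{DHIM}. To the best of our knowledge, no meta theorem for full first-order logic with weighted distances has been stated before.

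Our algorithm follows the plan of~\cite{GKS}. It localises with a neighbourhood cover, deletes the answer of Splitter in a game, and recurses. Three new ingredients are needed.
\begin{itemize}
\item A \emph{splitter game} in which Splitter deletes small balls (Section~\ref{sec:game}). Connector may choose many centres at once, and the length of the game does not depend on their number. This removes the need for a separate algorithm for distance independent sets.
\item \emph{Sparse neighbourhood covers} for nowhere dense metric graphs (Sections~\ref{sec:sep} and~\ref{sec:covers}). They come from a theorem on separating a set of terminals by few small balls.
\item A \emph{locality theorem for rounded types} (Section~\ref{sec:local}). The depth of the recursion depends on the radius of the deleted balls, so we cannot afford an error at each level. We let the rounding of a distance depend on the whole sequence of quantified vertices, and we arrange that it errs only once.
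\end{itemize}
The rank-preserving locality theorem of~\cite{GKS}, recently corrected and simplified in~\cite{GS,DT}, is not used. Computing local types inside the clusters of a cover is an idea from~\cite{GKS,DMS}, and the greedy choice of scattered vertices is an idea from~\cite{DT}.

The main algorithm is given in Section~\ref{sec:main}, and the lower bound in Section~\ref{sec:hard}.

\section{Preliminaries}

We write $[k]=\{1,\ldots,k\}$.

\medskip\noindent\textbf{Metric graphs.}
A metric graph $G$ is a finite graph whose edges have positive rational lengths. We regard each edge as a segment of its length. A \emph{point} is a vertex or an interior point of an edge, paths may start and end at points, and $\dist$ is the length of a shortest path. Subdividing an edge does not change this space, and we assume that all classes are closed under subdivision. The \emph{mesh} of $G$ is the largest length of an edge. Arithmetic on lengths has unit cost.

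Throughout, $n=|V(G)|$. We write $N_\rho(S)$ for the set of vertices at distance at most $\rho$ from $S$. For $U\subseteq V(G)$, we write $d_U$ for the distance in the induced subgraph $G[U]$. A vertex outside $U$ has $d_U$-distance $0$ from itself and $\infty$ from all other vertices.

\medskip\noindent\textbf{Sparse graphs.}
A \emph{depth-$h$ minor} of an ordinary graph is a minor whose branch sets are trees of radius at most $h$. A class of ordinary graphs is nowhere dense if for every $h$ it excludes some clique as a depth-$h$ minor. It is \emph{effectively} nowhere dense if this clique can be computed from $h$. Apart from Ramsey's theorem, our upper bounds need only the following structural fact.

\begin{lemma}[\cite{NO}; see {\cite[Section~3]{GKS}}]\label{lem:NO}
For every nowhere dense class $\mathcal B$ of ordinary graphs and every $\epsilon>0$ there is a $c$ such that $|E(B)|\le c\,|V(B)|^{1+\epsilon}$ for all $B\in\mathcal B$. If $\mathcal B$ is effectively nowhere dense, then $c$ is computable from $\epsilon$.
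\end{lemma}

\noindent\textbf{Logic.}
Formulas of $\FO^+$ are built with $\wedge,\vee,\exists,\forall$ from the literals
\[
x=y,\quad x\ne y,\quad P(x),\quad\neg P(x),\quad\dist(x,y)\le\tau,\quad\dist(x,y)>\tau .
\]
Here $P$ is a vertex colour and $\tau$ is a positive rational number. Quantifiers range over vertices. Note that $\phi$ implies $\phi^\delta$.

\section{Nowhere Dense Classes of Metric Graphs}\label{sec:nd}

\begin{definition}
Let $F$ be an ordinary graph and $\alpha,r>0$. An \emph{$(\alpha,r)$-model} of $F$ in $G$ is a family $(A_v)_{v\in V(F)}$ of nonempty sets of points, each a finite union of paths, such that
\begin{enumerate}
\item any two points of $A_v$ are joined by a path of length at most $r$ within $A_v$;
\item $A_u\cap A_v\ne\emptyset$ whenever $uv\in E(F)$;
\item $\dist(A_u,A_v)\ge\alpha$ whenever $u\ne v$ and $uv\notin E(F)$.
\end{enumerate}
\end{definition}

Let $K_t^\bullet$ be $K_t$ with every edge subdivided once. A model of $K_t^\bullet$ consists of sets $A_i$ and $A_{ij}$ for $i<j$ in $[t]$. Without the bound $r$, this is an \emph{$\alpha$-fat $K_t$-minor} in the sense of~\cite{GP}.

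\begin{definition}
A class $\C$ of metric graphs is \emph{nowhere dense} if for all $\alpha,r>0$ there is a $t$ such that no $G\in\C$ contains an $(\alpha,r)$-model of $K_t^\bullet$.
\end{definition}

\begin{remark}
Call $\C$ \emph{effectively} nowhere dense if $t$ is computable from rational $\alpha,r$. For such classes all constants below are computable. Theorem~\ref{thm:main} then gives a single algorithm with running time $f(\phi,\delta,\epsilon)\cdot\size G^{1+\epsilon}$ for a computable $f$, and likewise for Theorem~\ref{thm:scalefree}.
\end{remark}

\begin{example}\label{ex:classes}
(a) Take a model of $K_t^\bullet$ with $t\ge4$, and in each $A_{ij}$ a minimal path from $A_i$ to $A_j$. These paths are disjoint. At least three of them leave each $A_i$, so $A_i$ contains a vertex, and we obtain a $K_t$-minor of the underlying graph. Hence the $K_t$-minor-free graphs with arbitrary lengths form a nowhere dense class.

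(b) If all edges have length $1$, the minor in (a) has depth $O(r)$. Conversely, a depth-$h$ minor $K_t$ gives a $(1/3,2h+1)$-model of $K_t^\bullet$: cut each connecting edge into thirds and let $A_{ij}$ be the middle third. So for unit lengths we recover the usual notion.

(c) A model of $K_t^\bullet$ contains $t$ points at pairwise distances between $\alpha$ and $3r$. Hence a class is nowhere dense if its spaces have bounded doubling dimension.

(d) Suppose a class of unweighted graphs excludes some $\alpha_0$-fat clique minor. This holds for all classes with an excluded induced minor, such as string graphs. Give every edge of an $n$-vertex member the length $1/u(n)$, where $u$ is any integer function tending to infinity. The resulting class is nowhere dense, because for each $\alpha$ only finitely many members have $\alpha\,u(n)<\alpha_0$.
\end{example}

The next lemma is our link to the theory of sparse graphs.

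\begin{lemma}\label{lem:density}
Let $\C$ be nowhere dense and $\alpha,r>0$. Let $\mathcal B$ be the class of ordinary graphs $B$ such that, for some $G\in\C$, every subgraph of $B$ without isolated vertices has an $(\alpha,r)$-model in $G$. Then $\mathcal B$ is nowhere dense.
\end{lemma}

\begin{proof}
Suppose $B\in\mathcal B$ has a clique on $t+\binom t2$ vertices as a depth-$h$ minor, where $t\ge2$. Identify the branch trees with the vertices of $K_t^\bullet$. Let $F\subseteq B$ consist of these trees and one connecting edge for each edge of $K_t^\bullet$. Take a model of $F$ and unite its sets along each tree. The result is an $(\alpha,(2h+1)r)$-model of $K_t^\bullet$. Hence $t$ is bounded in terms of $h$.
\end{proof}

\section{A Splitter Game for Metric Graphs}\label{sec:game}

We first characterise nowhere density by a configuration that arises in long plays of the game.

\begin{definition}
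An \emph{$(\alpha,r)$-cascade} of length $\ell$ consists of points $c_1,\ldots,c_\ell$ and, for all $i<j$, a path $Q_{ij}$ of length at most $r$ from $c_i$ to $c_j$, such that $\dist(Q_{ij},Q_{i'j'})\ge\alpha$ whenever $j<i'$.
\end{definition}

\begin{lemma}\label{lem:cascade}
A class $\C$ is nowhere dense if, and only if, for all $\alpha,r>0$ the $(\alpha,r)$-cascades in its members have bounded length.
\end{lemma}

\begin{proof}
An $(\alpha,r)$-model of $K_t^\bullet$ gives an $(\alpha,3r)$-cascade of length $t$, with $c_i\in A_i$ and $Q_{ij}\subseteq A_i\cup A_{ij}\cup A_j$.

Conversely, let $\sigma=\alpha/30$ and $L=\lceil r/\sigma\rceil$. We show that a sufficiently long $(\alpha,r)$-cascade yields a $(\sigma,2r+\alpha)$-model of $K_t^\bullet$. Mark points $c_i=x_{ij}^0,\ldots,x_{ij}^L=c_j$ along $Q_{ij}$, at steps of length at most $\sigma$. Round the distances between marked points up to multiples of $\sigma$ and cap them at $\alpha$. By Ramsey's theorem we may pass to a long subsequence in which the rounded distance of $x_{ij}^a$ and $x_{i'j'}^b$ depends only on $a$, $b$ and the order type of $(i,j,i',j')$.

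Let $f(a)$ be the rounded distance of $x_{ij}^a$ and $x_{ij'}^a$ for $j\ne j'$. Let $g(a)$ be that of $x_{ij}^a$ and $x_{i'j}^a$ for $i\ne i'$. Then $f(0)=g(L)=0$, and both functions change by at most $2\sigma$ from $a$ to $a+1$. Going from $x_{12}^a$ via $x_{14}^a$ to $x_{34}^a$ shows that
\begin{equation}\label{eq:fg}
f(a)+g(a)\ge30\sigma .
\end{equation}
Suppose that $i,j,i',j'$ are even and that $\dist(x_{ij}^a,x_{i'j'}^b)\le\beta$, where $\beta<\alpha$ is a multiple of $\sigma$. If $j\notin\{i',j'\}$, then replacing $j$ by $j+1$ preserves the order type, and similarly for $i$. The triangle inequality gives
\begin{equation}\label{eq:shift}
j\notin\{i',j'\}\ \Rightarrow\ f(a)\le2\beta,\qquad\qquad i\notin\{i',j'\}\ \Rightarrow\ g(a)\le2\beta .
\end{equation}

Now let $b$ be the least position with $g(b)\le4\sigma$, and let $a<b$ be the largest position with $f(a)\le4\sigma$. By~\eqref{eq:fg}, these exist and $b\ge a+2$. Strictly between $a$ and $b$, both $f$ and $g$ exceed $4\sigma$. Choose even indices $i_0<I<J<j_0$, where $I$ and $J$ are sets with $|I|=t$ and $|J|=\binom t2$. For $i\in I$ and $j\in J$, define
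\begin{itemize}
\item $A_i$ as the ball of radius $5\sigma$ around $x_{ij_0}^a$,
\item $B_j$ as the ball of radius $5\sigma$ around $x_{i_0j}^b$,
\item $M_{ij}$ as the part of $Q_{ij}$ from position $a+1$ to position $b-1$.
\end{itemize}
Then $M_{ij}$ meets $A_i$ and $B_j$. We claim that any other two of these sets have distance at least $\sigma$.

If two different paths $M_{ij}$ were closer, two of their marked points would be within $2\sigma$. By~\eqref{eq:shift}, $f$ or $g$ would be at most $4\sigma$ at a position strictly between $a$ and $b$, which is impossible. If $M_{ij}$ were closer to a ball other than $A_i$ and $B_j$, some $x_{ij}^h$ would be within $7\sigma$ of the centre of that ball. Neither $i$ nor $j$ is an index of this centre, so $f(h)+g(h)\le28\sigma$, contrary to~\eqref{eq:fg}. Finally, if two balls were closer, their centres would be within $11\sigma$. If one of them is some $A_i$, this gives $g(a)\le22\sigma$, and otherwise it gives $f(b)\le22\sigma$. Both contradict~\eqref{eq:fg}.

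Assign to each pair $i<i'$ in $I$ its own $j\in J$, and put $A_{ii'}=M_{ij}\cup B_j\cup M_{i'j}$. This is the required model.
\end{proof}

\begin{definition}[Splitter game]
The \emph{$(\alpha,r)$-splitter game} on $G$ starts with $U_0=V(G)$. Round $i$ has three steps.
\begin{enumerate}
\item Connector chooses sets $C_i\subseteq A_i\subseteq U_{i-1}$ with $d_{A_i}(v,C_i)\le r$ for all $v\in A_i$. The vertices in $C_i$ are called \emph{centres}.
\item Splitter chooses a set $W_i\subseteq V(G)$.
\item Connector chooses a set $U_i\subseteq A_i\setminus N_{2\alpha}(W_i)$.
\end{enumerate}
Splitter wins as soon as $U_i=\emptyset$.
\end{definition}

Connector measures distances in the current subgraph, whereas Splitter's balls are measured in $G$. This matters because subgraphs of $G$ may have large fat minors.

\begin{theorem}\label{thm:game}
Let $\C$ be nowhere dense and $\alpha,r>0$. There is an $\ell$ such that on every $G\in\C$ Splitter wins within $\ell$ rounds, using sets of size $|W_j|\le(2r/\alpha+1)\,|C_j|\sum_{i<j}|C_i|$.
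\end{theorem}

\begin{proof}
In round $j$, Splitter considers all $i<j$, $c\in C_i$ and $c'\in C_j$ with $d_{A_i}(c,c')\le2r$, and fixes a shortest path $Q(c,c')$ in $G[A_i]$. He walks along it from $c$. He selects $c$, and then each vertex that lies more than $\alpha$ beyond the last selected one. The set $W_j$ consists of all selected vertices. Thus every vertex of $U_j$ has distance more than $\alpha$ from every vertex of these paths.

Suppose $v\in U_\ell$. For each $i\le\ell$ choose $c_i\in C_i$ with $d_{A_i}(v,c_i)\le r$. For $i<j$ we have $A_j\subseteq A_i$, so $Q_{ij}=Q(c_i,c_j)$ is defined. If $j<i'$, then $Q_{i'j'}$ lies in $G[U_j]$. The distance between two vertex-disjoint subgraphs is attained at vertices, so $\dist(Q_{ij},Q_{i'j'})>\alpha$. We have found an $(\alpha,2r)$-cascade of length $\ell$, and Lemma~\ref{lem:cascade} bounds $\ell$.
\end{proof}

\begin{remark}\label{rem:strategy}
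When a centre $c\in C_i$ is played, we compute a shortest-path tree from $c$ in $G[A_i]$ up to radius $2r$. With each vertex of the tree we store the list of vertices selected on its path, which is obtained from the list of its parent. This takes time $O(\size{G[A_i]}\log n)$. Splitter's later answers need one look-up for each pair of centres.
\end{remark}

\section{Separating Terminals by Small Balls}\label{sec:sep}

The following theorem is the main structural result of the paper. It says that a set of terminals can be split into small groups by deleting few small balls, with a nearly optimal trade-off between the two numbers.

\begin{theorem}\label{thm:sep}
Let $\C$ be nowhere dense and $r,\rho,\epsilon>0$. There are $c\ge1$ and $\mu>0$ with the following property. Given $G\in\C$ of mesh at most $\mu$, a set $T\subseteq V(G)$ of \emph{terminals} and $m\ge1$, one can compute in time $O(m\size G^{1+\epsilon})$ a set $S\subseteq V(G)$ such that
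\begin{enumerate}
\item $|S|\le c|T|/m$, and
\item every vertex is joined to at most $cmn^\epsilon$ terminals by paths of length at most $r$ that avoid $N_\rho(S)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Put
\[
D=\lceil2/\epsilon\rceil,\quad\sigma=\frac\rho{16D},\quad J=\lceil r/\sigma\rceil,\quad\mu=\alpha=\frac\sigma{3J},\quad L=3J^2+1,\quad\epsilon'=\frac\epsilon{2J}.
\]
Let $\mathcal B$ be the class of Lemma~\ref{lem:density} for $(\alpha,4J\sigma)$. By Lemma~\ref{lem:NO} there is a $c_0\ge1$ such that $|E(B)|\le c_0n^{\epsilon'}|V(B)|$ for all $B\in\mathcal B$ with at most $2n$ vertices. Define
\[
m_1=m,\qquad m_{j+1}=16Lc_0n^{\epsilon'}m_j,\qquad\rho_j=\rho/2+3(j-1)\alpha .
\]
Starting from $S_0=\emptyset$, we construct sets $S_1\subseteq\cdots\subseteq S_J$ with $|S_j|\le j|T|/m$ and the following property.
\begin{quote}
$(*_j)$\quad Every vertex is joined to at most $m_j$ terminals by paths of length at most $j\sigma$ that avoid $N_{\rho_j}(S_j)$.
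\end{quote}
Since $\rho_J\le\rho$ and $m_J=O(mn^{\epsilon/2})$, the set $S=S_J$ then proves the theorem.

\medskip\noindent\emph{The construction.}
Suppose $S_j$ is given. Call a vertex \emph{heavy} if it is joined to more than $m_{j+1}$ terminals by paths of length at most $(j+1)\sigma$ that avoid $N_{\rho_{j+1}}(S_j)$. We find the heavy vertices by Dijkstra's algorithm from all terminals at once, where each vertex accepts only its $\lfloor m_{j+1}\rfloor+1$ nearest terminals.

Next we compute a set $Z$ of heavy vertices that have pairwise distance more than $8\sigma$, such that every heavy vertex is within $8\sigma D=\rho/2$ of $Z$. We use the ruling set method of~\cite{AGLP}. Give the vertices distinct names with $D$ digits in base $\lceil n^{1/D}\rceil$, and start with all heavy vertices as candidates. For each digit position, and each value $a$ in increasing order, discard the candidates with a larger digit that are within $8\sigma$ of a remaining candidate with digit $a$. After a position has been treated, candidates within $8\sigma$ of each other agree in it. A vertex discarded for this position is within $8\sigma$ of one that survives it. So the final set $Z$ is as required, and we have used $O(n^{1/D})$ shortest-path computations.

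Let $S_{j+1}=S_j\cup Z$. All heavy vertices lie in $N_{\rho_{j+1}}(Z)$, so $(*_{j+1})$ holds. The running time is within the stated bound. It remains to prove $|Z|\le|T|/m$. For $j=0$ this is clear, because the balls of radius $\sigma$ around the vertices of $Z$ are disjoint and each contains more than $m$ terminals. So let $j\ge1$.

\medskip\noindent\emph{Legs.}
For each $z\in Z$ choose $\lceil m_{j+1}\rceil$ paths to distinct terminals, as in the definition of a heavy vertex. We call them \emph{legs}. The \emph{inner part} of a leg is its initial segment of length $2\sigma$ at $z$, and the \emph{outer part} is the rest, including the dividing point. If the leg is shorter, the inner part is the whole leg and the outer part is just the terminal. An outer part has length at most $(j-1)\sigma$.

Let $Q$ be a leg from $z$ to $t$. A vertex $z'\in Z\setminus\{z\}$ \emph{disturbs} $Q$ if $\dist(z',Q)\le3\sigma$. A terminal $t'\ne t$ \emph{disturbs} $Q$ if the outer part of some leg ending in $t'$ has distance less than $\alpha$ from $Q$.

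The leg $Q$ is covered by $J+1$ balls of radius $\sigma$, and each of their centres is within $4\sigma$ of at most one vertex of $Z$. Hence at most $J+1\le L$ vertices of $Z$ disturb $Q$.

To count terminals, choose at most $L$ vertices of $Q$ such that every point of $Q$ is within $2\alpha$ of one of them. This is possible because $Q$ has length at most $3J^2\alpha$ and the mesh is at most $\alpha$. If $t'$ disturbs $Q$, we can walk from $t'$ along an outer part and then along a path of length less than $3\alpha$ to a chosen vertex. This walk has length at most $(j-1)\sigma+3\alpha\le j\sigma$. It avoids $N_{\rho_j}(S_j)$, because legs avoid $N_{\rho_j+3\alpha}(S_j)$. By $(*_j)$, at most $Lm_j$ terminals disturb $Q$.

\medskip\noindent\emph{Sampling.}
Regard $T$ and $Z$ as disjoint sets. Independently, keep each terminal with probability $p=1/(2Lm_j)$ and each vertex of $Z$ with probability $p'=1/(2L)$. A leg \emph{survives} if both of its ends are kept and nothing that disturbs it is kept. This happens with probability at least $pp'/4$. Let $B$ be the bipartite graph on the kept vertices whose edges are the surviving legs.

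We claim that $B\in\mathcal B$. Let $F\subseteq B$ have no isolated vertices. For $z\in V(F)\cap Z$, let $A_z$ be the union of the inner parts of the legs of $F$ at $z$. For $t\in V(F)\cap T$, let $A_t$ be the union of the outer parts of the legs of $F$ at $t$. These sets have intrinsic diameter at most $4J\sigma$, and the sets of adjacent vertices meet. For non-adjacent vertices there are three cases.
\begin{itemize}
\item We have $\dist(A_z,A_{z'})>4\sigma$, because $\dist(z,z')>8\sigma$.
\item We have $\dist(A_t,A_{t'})\ge\alpha$, because $t'$ is kept and so disturbs no surviving leg at $t$.
\item If $zt\notin E(F)$, then the legs of $F$ at $t$ start at other vertices of $Z$. They are not disturbed by $z$, so $\dist(A_t,A_z)>\sigma$.
\end{itemize}
Thus we have an $(\alpha,4J\sigma)$-model of $F$, which proves the claim.

Taking expectations in $|E(B)|\le c_0n^{\epsilon'}|V(B)|$, we obtain
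\[
|Z|\,m_{j+1}\,pp'/4\ \le\ c_0n^{\epsilon'}\big(p|T|+p'|Z|\big).
\]
The left-hand side equals $2c_0n^{\epsilon'}p'|Z|$. Hence $|Z|\le(p/p')|T|=|T|/m_j\le|T|/m$.
\end{proof}

The sampling occurs only in the analysis. The algorithm is deterministic.

\section{Sparse Neighbourhood Covers}\label{sec:covers}

Consider a partition of $V(G)$ into linearly ordered \emph{cells}. A vertex $v$ \emph{weakly $r$-reaches} a cell $Y$ if some path of length at most $r$ from $v$ to $Y$ meets no cell smaller than $Y$. For singleton cells and unit lengths, this is the notion behind the weak colouring numbers~\cite{KY}.

\begin{theorem}\label{thm:cells}
Let $\C$ be nowhere dense and $r,\eta,\epsilon>0$. There is a $\mu>0$ such that, for $G\in\C$ of mesh at most $\mu$, one can compute in time $O(\size G^{1+\epsilon})$ an ordered partition into cells with the following properties.
\begin{enumerate}
\item Every cell $Y$ has a \emph{root} $y\in Y$ with $d_Y(v,y)\le\eta$ for all $v\in Y$.
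\item Every vertex weakly $r$-reaches $O(n^\epsilon)$ cells.
\end{enumerate}
\end{theorem}

\begin{proof}
We may assume $n\ge2$. Fix an integer $k>3/\epsilon$ and let $\rho=\eta/(2k)$. We apply Theorem~\ref{thm:sep} with the parameters $r+\eta$, $\rho$, $\epsilon/3$ and with $m=cn^{\epsilon/3}$. Let $T_0=V(G)$, and let $T_{i+1}$ be the set $S$ obtained for the terminals $T_i$. Then $|T_{i+1}|\le|T_i|n^{-\epsilon/3}$, so $T_k=\emptyset$.

Assign each vertex $v$ to the pair $(i,u)$ with $u\in T_i$ that minimises $\dist(v,u)-2i\rho$. Ties are broken by a fixed order on the pairs. The vertices assigned to $(i,u)$ form a cell of \emph{level} $i$ with root $u$. One run of Dijkstra's algorithm computes all cells. Since $v\in T_0$, the minimum is at most $0$, so $\dist(v,u)\le2i\rho\le\eta$. All vertices on a shortest path from $v$ to $u$ are assigned to $(i,u)$ as well. This proves (1).

Order the cells so that higher levels come first. For a vertex in $N_\rho(T_{i+1})$ the minimum is at most $\rho-2(i+1)\rho<-2i\rho$, so its cell has level greater than $i$. Suppose that $v$ weakly $r$-reaches a cell $Y$ of level $i$. Extend the path within $Y$ to the root, which belongs to $T_i$. The resulting walk has length at most $r+\eta$ and meets only cells of level at most $i$. It therefore avoids $N_\rho(T_{i+1})$. By Theorem~\ref{thm:sep}, there are $O(n^{2\epsilon/3})$ such cells for each $i$.
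\end{proof}

We fix such a partition and derive two consequences. The first provides approximate distances in $G$ without a search through the whole graph.

\begin{corollary}\label{cor:oracle}
After preprocessing in time $O(n^\epsilon\size G\log n)$, one can evaluate in time $O(n^\epsilon)$ a function $\tilde d$ on pairs of vertices such that $\tilde d(x,y)\ge\dist(x,y)$ always, and $\tilde d(x,y)\le\dist(x,y)+2\eta$ whenever $\dist(x,y)\le r-\eta$.
\end{corollary}

\begin{proof}
For each cell $Y$ in increasing order, run Dijkstra's algorithm from its root up to radius $r$ in the subgraph induced by the cells $Y'\ge Y$. Store the distances $e_Y(v)$ that are found. Each vertex is reached $O(n^\epsilon)$ times. Let $\tilde d(x,y)=\min_Y(e_Y(x)+e_Y(y))$. The upper bound is witnessed by the least cell that meets a shortest path from $x$ to $y$.
\end{proof}

The second adapts the cover construction of~\cite{GKS}. For $K\subseteq U$ write $N_s^U(K)=\{v:d_U(v,K)\le s\}$.

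\begin{corollary}\label{cor:cover}
Let $U$ be a union of cells and $\eta\le s\le r/4$. In time $O(n^\epsilon\size{G[U]}\log n)$ one can partition $U$ into \emph{cores} $K$ and compute the subgraphs $G[A_K]$, where $A_K$ is the union of the cells that meet $N_s^U(K)$, such that
\begin{enumerate}
\item $N_s^U(K)$ has $d_U$-diameter at most $6s$;
\item $A_K$ contains a vertex $c_K$ with $d_{A_K}(v,c_K)\le5s$ for all $v\in A_K$;
\item every vertex lies in $O(n^\epsilon)$ of the sets $A_K$.
\end{enumerate}
\end{corollary}

\begin{proof}
Put $v\in U$ into the core $K_Y$, where $Y$ is the least cell that meets $N_s^U(v)$. For $K=K_Y$, let $c_K$ be the root of $Y$. Any $x\in N_s^U(v)$ is joined to $Y$ via $v$ by a walk of length at most $2s$ inside $N_s^U(v)$. This walk meets no cell smaller than $Y$. It can be extended at one end to $c_K$ at cost $\eta$, and at the other end to any vertex in the cell of $x$ at cost $2\eta$. This gives (1) and (2). It also shows that every vertex of $A_K$ weakly $r$-reaches $Y$, which gives (3).

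To find the cores, treat the cells $Y\subseteq U$ in increasing order. Search from $Y$ up to radius $s$ within the cells $Y'\ge Y$ of $U$, and assign to $K_Y$ the vertices reached for the first time. A further search from each core gives $A_K$. Every vertex is visited $O(n^\epsilon)$ times.
\end{proof}

\section{Locality of Rounded Types}\label{sec:local}

In this section we fix an integer $q\ge1$ and rationals $R\ge\delta>0$. We put
\[
\eta=\delta/20,\qquad s_k=2^{(q+3)(q-k)}R\quad(0\le k\le q),\qquad r=2^{q+1}s_0 .
\]
We also fix a graph $G$ with cells as in Theorem~\ref{thm:cells} for these $r$ and $\eta$ and some exponent $\epsilon'$. Let $\Lambda$ consist of $\infty$ and the multiples of $\eta$ in $[0,R+\delta]$.

\subsection{Roundings and types}

An \emph{instance} is a triple $I=(U,P,\chi)$. Here the \emph{arena} $U$ is a union of cells, $P\subseteq V(G)$ is the range of the quantifiers, and $\chi$ maps $P$ to a finite set of colours. We do not require $P\subseteq U$. The size of $I$ is $|I|=|P|+\size{G[U]}$. Constants in this section may depend on the number of colours.

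\begin{definition}
A \emph{rounding} of $I$ assigns to every tuple $\bar a=(a_1,\ldots,a_k)\in P^k$ with $k\le q$, and to every $i<k$, a value $\lambda(\bar a,i)\in\Lambda$ such that
\begin{enumerate}
\item[(R1)] $\lambda(\bar a,i)\ge\dist(a_i,a_k)$;
\item[(R2)] $\lambda(\bar a,i)\le d_U(a_i,a_k)+\delta$ whenever $a_i\ne a_k$ and $d_U(a_i,a_k)\le R$.
\end{enumerate}
\end{definition}

Condition (R1) refers to all of $G$, whereas (R2) refers to the arena. The value may depend on the entire tuple, not only on $a_i$ and $a_k$.

Given a rounding, the \emph{record} of $\bar a$ consists of the colour $\chi(a_k)$, the set of all $i<k$ with $a_i=a_k$, and the values $\lambda(\bar a,i)$. The \emph{type} of $\bar a$ consists of the records of its nonempty prefixes and, if $k<q$, the set of the types of all $\bar ab$ with $b\in P$. This also defines the type of the empty tuple. The number of types is bounded in terms of $q$, $|\Lambda|$ and the number of colours. To \emph{solve} $I$ means to compute, for some rounding, the types of all $a\in P$. The rounding itself is never computed.

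If $U=\emptyset$, the constant $\infty$ is a rounding. The type of $a$ then depends only on $\chi(a)$ and the sizes of the colour classes, counted up to $q$. So such instances can be solved in linear time.

\begin{lemma}\label{lem:eval}
Let $\phi(x)$ have quantifier rank less than $q$ and thresholds at most $R$, and let its quantifiers range over $P$. Let $\chi(v)$ be the set of predicates of $\phi$ that hold at $v$. From a solution of $(V(G),P,\chi)$ one can compute in linear time a set $Q\subseteq P$ that contains all vertices of $P$ satisfying $\phi$, and only vertices satisfying $\phi^\delta$.
\end{lemma}

\begin{proof}
Rename the variables so that the free variable is $x_1$ and the quantifiers along each branch of $\phi$ bind $x_2,x_3,\ldots$ in this order. For $i\le j$, let $\lambda_{ij}=0$ if $a_i=a_j$, and $\lambda_{ij}=\lambda((a_1,\ldots,a_j),i)$ otherwise. Declare $\dist(x_i,x_j)\le\tau$ true if $\lambda_{ij}\le\tau+\delta$, and declare $\dist(x_i,x_j)>\tau$ true if $\lambda_{ij}>\tau$. By (R1) and (R2), a true literal is declared true, and a literal that is declared true has a true relaxation. Both implications are preserved by $\wedge,\vee,\exists,\forall$. The declared value of $\phi$ at $a$ depends only on the type of $a$.
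\end{proof}

\subsection{Removing balls}

\begin{lemma}\label{lem:remove}
Let $I=(U,P,\chi)$ be an instance and let $W\subseteq V(G)$ have bounded size. In time $O(n^{\epsilon'}|I|)$ one can compute an instance $I'=(U',P,\chi')$ with $U'\subseteq U\setminus N_{2\eta}(W)$ and a bounded number of colours, such that a solution of $I'$ yields a solution of $I$ in linear time.
\end{lemma}

\begin{proof}
Remove from $U$ every cell whose root $y$ satisfies $\tilde d(w,y)\le5\eta$ for some $w\in W$. By Corollary~\ref{cor:oracle}, this removes all vertices of $N_{2\eta}(W)$, and only vertices of $N_{6\eta}(W)$. For $w\in W$ and $v\in P$, let $e_w(v)$ be the least element of $\Lambda$ that is at least $\tilde d(w,v)$. If $\dist(w,v)\le R+6\eta$, then $e_w(v)\le\dist(w,v)+3\eta$. Let $\chi'(v)$ consist of $\chi(v)$ and all values $e_w(v)$.

Given a rounding $\lambda'$ of $I'$, put
\[
\lambda(\bar a,i)=\min\Big\{\lambda'(\bar a,i),\ \min_{w\in W}\big(e_w(a_i)+e_w(a_k)\big)\Big\},
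\]
where values above $R+\delta$ are replaced by $\infty$. Clearly (R1) holds. For (R2), take a shortest path from $a_i$ to $a_k$ in $G[U]$, of length $l\le R$. If it lies in $G[U']$, then $\lambda'(\bar a,i)\le l+\delta$. Otherwise it passes within $6\eta$ of some $w\in W$, and then $e_w(a_i)+e_w(a_k)\le l+18\eta\le l+\delta$. So $\lambda$ is a rounding of $I$. Its records are determined by the records for $\lambda'$ of the prefixes. Hence types for $\lambda'$ can be translated into types for $\lambda$.
\end{proof}

This is the only place where an error is introduced. Each path is affected either by the error in $\lambda'$ or by the new error, never by both.

\subsection{The locality theorem}

Let $I=(U,P,\chi)$, let $K\subseteq U\cup P$, and let $0\le k\le q$. The \emph{height} of a vertex $v$ with respect to $(K,k)$ is $\lceil d_U(v,K)/s_k\rceil$. The \emph{zone} of $(K,k)$ is the set of vertices of height at most $2^q$. The \emph{local instance} $I[K,k]$ is defined as follows. Its arena is the union of the cells of $U$ that meet the zone. Its quantifiers range over the vertices of $P$ in the zone. The colour of such a vertex consists of its colour under $\chi$ and its height.

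For $k\in[q]$, let $\K_k$ consist of the cores given by Corollary~\ref{cor:cover} for $s=2^qs_k$, together with the singletons of $P\setminus U$. As $6\cdot2^qs_k<s_{k-1}$, we have the following.
\begin{equation}\label{eq:diam}
\text{For $K\in\K_k$, the zone of $(K,k)$ has $d_U$-diameter less than $s_{k-1}$.}
\end{equation}

\begin{theorem}[Locality Theorem]\label{thm:local}
Suppose that the instances $I[K,k]$ have been solved for all $k\in[q]$ and $K\in\K_k$. Then one can compute in time $O(|I|\log n)$ a set $Z\subseteq P$ such that a solution of $I[Z,0]$ yields a solution of $I$ in linear time. The size of $Z$ is bounded in terms of $q$, $|\Lambda|$ and the number of colours of $I$.
\end{theorem}

\begin{proof}
For $v\in P$ and $k\in[q]$, let $\gamma_k(v)$ be the type of $v$ in $I[K,k]$, where $v\in K\in\K_k$.

\medskip\noindent\emph{The choice of $Z$.}
For $k\in[q]$, a type $\gamma$ and $h\in[2^q]$, let $X(k,\gamma,h)$ be the set of all $v\in P$ with $\gamma_k(v)=\gamma$ whose height with respect to $(Z,0)$ exceeds $h$. We want the following property.
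\begin{quote}
$(\dagger)$\quad Each set $X(k,\gamma,h)$ is empty or contains $q$ vertices of pairwise $d_U$-distance more than $s_0$.
\end{quote}
Start with $Z=\emptyset$. In each nonempty set $X(k,\gamma,h)$, try to choose $q$ such vertices greedily. If this fails, add the chosen vertices to $Z$ and start again. All vertices of the offending set now have height at most $1$, so this set becomes empty and stays empty. Hence the process ends after at most one failure for each triple $(k,\gamma,h)$, and then $(\dagger)$ holds. It uses a bounded number of shortest-path computations in $G[U]$.

\medskip\noindent\emph{Splitting a tuple into groups.}
We read a tuple $(a_1,a_2,\ldots)$ of length at most $q$ from left to right and distribute its entries into \emph{groups}. A group $g$ has a set $K_g$, a birth time $k_g$, a tuple of members, and an interval $[\lo_g,\hi_g]$. By the $g$-height of a vertex we mean its height with respect to $(K_g,k_g)$. At the start there is one group, with set $Z$, birth time $0$, no members, and interval $[0,2^q]$.

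When $a_k$ is read, let $\md_g=(\lo_g+\hi_g)/2$ for each existing group $g$. We say that $g$ \emph{claims} the vertices of $g$-height at most $\md_g$.
\begin{itemize}
\item If $g$ claims $a_k$, then $a_k$ is appended to $g$, and $\lo_g$ is raised to $\md_g$.
\item If $g$ does not claim $a_k$, then $\hi_g$ is lowered to $\md_g$.
\item If no group claims $a_k$, a new group is born. It has birth time $k$, the set $K\in\K_k$ containing $a_k$, the single member $a_k$, and the interval $[0,2^q]$.
\end{itemize}
An interval is halved at most $q$ times. So all these numbers are integers, and $\lo_g<\md_g<\hi_g$ in each step. At all times, the members of $g$ have $g$-height at most $\lo_g$, and the other entries read after the birth of $g$ have $g$-height greater than $\hi_g$.

No vertex is claimed by two groups. To see this, let $g$ be older than $g'$ and let $a$ be the first member of $g'$. Then $d_U(a,K_g)>\hi_g\,s_{k_g}$. A vertex claimed by $g$ is within $(\hi_g-1)s_{k_g}$ of $K_g$, so its $d_U$-distance from $a$ exceeds $s_{k_g}\ge s_{k_{g'}-1}$. By~\eqref{eq:diam}, it lies outside the zone of $g'$.

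\medskip\noindent\emph{The rounding.}
Each group $g$ has the local instance $I[K_g,k_g]$, and the given solution refers to a rounding of it. If $a_i$ and $a_k$ belong to the same group, let $\lambda(\bar a,i)$ be the value that this rounding assigns to the tuple of members of the group and the position of $a_i$ in it. Otherwise let $\lambda(\bar a,i)=\infty$.

Condition (R1) is inherited. For (R2), suppose first that $a_i$ and $a_k$ lie in different groups, and let $g$ be the older one. One of the two vertices has $g$-height at most $\lo_g$, and the other has $g$-height greater than $\hi_g\ge\lo_g+1$. So $d_U(a_i,a_k)>s_{k_g}\ge R$. In particular, the two vertices are distinct. Now suppose that both lie in $g$. Their $g$-heights are at most $2^q-1$, so a path of length at most $R$ between them in $G[U]$ stays in the zone. Thus (R2) follows from (R2) for the local instance. Hence $\lambda$ is a rounding of $I$.

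\medskip\noindent\emph{The types.}
The \emph{state} of a tuple consists of the distribution of its positions into groups and, for each group, its birth time, its interval, and the type of its tuple of members in its local instance. There are boundedly many states. The state of a tuple determines the records of all its prefixes.

Let $\bar a$ have length $k-1<q$. We show how to compute the set of states of all extensions $\bar ab$ from the state of $\bar a$.

The vertices $b$ appended to a group $g$ are exactly the vertices of $P$ of $g$-height at most $\md_g$, since no other group claims them. They all belong to the local instance of $g$, and their height is part of their colour there. So the possible new types of $g$ can be read off from its current type. The rest of the new state follows from the rules above.

If $b$ is claimed by no group, then the new state is determined by $\gamma_k(b)$. Let $h$ be the midpoint of the interval of the initial group. We claim that the values of $\gamma_k(b)$ for unclaimed $b$ are exactly the $\gamma$ with $X(k,\gamma,h)\ne\emptyset$. An unclaimed vertex $b$ lies in $X(k,\gamma_k(b),h)$. Conversely, if $X(k,\gamma,h)\ne\emptyset$, take $q$ of its vertices as in $(\dagger)$. The initial group claims none of them. There are at most $k-1<q$ other groups, and by~\eqref{eq:diam} each claims at most one. So one of the $q$ vertices is unclaimed.

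By downward induction on the length of the tuple, its type is therefore a computable function of its state. This function depends only on which of the sets $X(k,\gamma,h)$ are empty. The state of each one-element tuple is available from the given solutions, so we obtain the types of all $a\in P$ in linear time.
\end{proof}

\section{The Main Algorithm}\label{sec:main}

\subsection{Fixed thresholds}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $\delta$ is rational. Let $q$ exceed the quantifier rank of $\phi$. Let $R\ge\delta$ be at least every threshold of $\phi^\delta$. Define $\eta$, $s_k$ and $r$ as in Section~\ref{sec:local}.

First delete all edges longer than $R$. This does not change distances up to $R$, so it does not change $\phi(G)$ or $\phi^\delta(G)$. For the same reason, an $(\alpha,r')$-model with $\alpha\le R$ in the new graph is also one in the old graph. So the new graphs still form a nowhere dense class.

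Let $\ell$ be the bound of Theorem~\ref{thm:game} for the $(\eta,r)$-splitter game on this class, and put $\epsilon'=\epsilon/(\ell+3)$. Note that $\ell$ does not depend on $\epsilon'$. Let $\mu$ be given by Theorem~\ref{thm:cells} for $r,\eta,\epsilon'$, and subdivide $G$ to mesh at most $\mu$. This increases its size by a constant factor. Compute the cells and the function $\tilde d$. Let $P_0$ be the set of original vertices. By Lemma~\ref{lem:eval}, it suffices to solve the instance $(V(G),P_0,\chi)$.

We solve instances recursively. A call at depth $i$ receives an instance $I=(U,P,\chi)$ together with a play of $i$ rounds of the splitter game that ends with $U_i=U$. If $U=\emptyset$ or $P=\emptyset$, the instance is solved directly. Otherwise we compute $\K_1,\ldots,\K_q$ and apply Theorem~\ref{thm:local}. For this we must solve the instances $I[K,k]$, and afterwards $I[Z,0]$.

Let $I_1$ be one of these local instances, and suppose that its arena $A$ is nonempty. Connector plays $A_{i+1}=A$. If $I_1=I[K,k]$, she chooses the single centre $c_K$ of Corollary~\ref{cor:cover}. This is legal because $5\cdot2^qs_k\le r$. If $I_1=I[Z,0]$, she chooses the centres $Z\cap U$. This is legal because every vertex of $A$ is within $2^qs_0+2\eta\le r$ of $Z\cap U$ in $G[A]$. Let $W$ be Splitter's answer. We apply Lemma~\ref{lem:remove} to $I_1$ and $W$. The arena of the resulting instance is a legal choice of $U_{i+1}$. We solve that instance recursively and translate the solution back to $I_1$.

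By Theorem~\ref{thm:game}, the arena is empty at depth $\ell$. The correctness of the algorithm follows from Lemma~\ref{lem:remove} and Theorem~\ref{thm:local}.

It remains to analyse the running time. The number of colours at depth $i$ bounds $|Z|$, and hence the number of centres in round $i+1$. The numbers of centres in the first $i+1$ rounds bound $|W|$, and hence the number of colours at depth $i+1$. By induction, all these quantities are bounded independently of $G$.

By Corollary~\ref{cor:cover}, the local instances of $I$ have total size $O(n^{\epsilon'}|I|)$. So the instances at depth $i$ have total size $O(n^{i\epsilon'}\size G)$. Apart from its recursive calls, a call takes time $O(n^{2\epsilon'}|I|\log n)$. This includes Splitter's answers, which are computed as in Remark~\ref{rem:strategy}. The total time is $O(n^{(\ell+2)\epsilon'}\size G\log n)=O(\size G^{1+\epsilon})$.
\end{proof}

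\subsection{Arbitrary thresholds}

To handle thresholds $\tau_1\ge\cdots\ge\tau_p$ of unrelated sizes, we bring them all to the scale $1$. Let $G_s$ be a copy of $G$ with all lengths divided by $\tau_s$. Let $G^*$ consist of the disjoint copies $G_1,\ldots,G_p$ and, for each $v\in V(G)$, a new vertex $v^*$ joined to every copy $v_s$ of $v$ by an edge of length $2$. We call these $p$ edges the \emph{star} of $v$.

\begin{lemma}\label{lem:star}
Let $\C$ be nowhere dense and closed under scaling, and fix $p$. Then the graphs $G^*$, for all $G\in\C$ and all $\tau_1,\ldots,\tau_p$, form a nowhere dense class.
\end{lemma}

\begin{proof}
We use Lemma~\ref{lem:cascade}. Consider a long $(\alpha,r)$-cascade in $G^*$, where $\alpha\le r$. By Ramsey's theorem we may assume that all its paths meet the same copies $G_s$. If they meet none, they all lie in one star, because their union is connected. A star has room for only boundedly many paths at pairwise distance $\alpha$, so the length of the cascade is bounded.

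Otherwise, let $s$ be the least index of a copy that is met. Let $\pi$ map each point of a copy to the corresponding point of $G_s$, and the star of $v$ to $v_s$. On a copy $G_{s'}$ with $s'\ge s$, the map $\pi$ multiplies lengths by the ratio $\tau_{s'}/\tau_s\le1$. So $\pi$ does not lengthen the paths of the cascade.

Let $\beta=\alpha/(16r)$. At most $p-1$ of these ratios are smaller than $1$. Hence for some $\kappa\in\{1,\beta,\ldots,\beta^{p-1}\}$ no ratio lies in $[\kappa\beta,\kappa)$. Call a copy \emph{coarse} if its ratio is at least $\kappa$. Every path $Q$ of the cascade meets the coarse copy $G_s$. The parts of $Q$ outside the coarse copies are mapped to a total length of at most $\kappa\beta r=\kappa\alpha/16$. We can therefore mark a fixed number of points of $Q$, all in coarse copies, so that every point of $\pi(Q)$ is within $\kappa\alpha/8$ of the image of a marked point.

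Apply Ramsey's theorem again. We may assume that the $a$-th marked points of all paths lie in the same copy. We may also assume that, for $j<i'$, it depends only on $a$ and $b$ whether the images of the $a$-th marked point of $Q_{ij}$ and the $b$-th marked point of $Q_{i'j'}$ are within $3\kappa\alpha/8$. Suppose that they are, for some $a$ and $b$. Comparing with $Q_{56}$, we see that the images of the $a$-th marked points of $Q_{12}$ and $Q_{34}$ are within $3\kappa\alpha/4$. These two points lie in the same coarse copy, so their distance is at most $3\alpha/4$. This is a contradiction.

Hence the walks $\pi(Q_{ij})$ and $\pi(Q_{i'j'})$ have distance at least $\kappa\alpha/8$ whenever $j<i'$. They contain a $(\beta^p\alpha/8,r)$-cascade in $G_s\in\C$, whose length is bounded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:scalefree}]
We may assume $\delta\le1$. Form $G^*$ for the thresholds of $\phi$. Give $v^*$ the colours of $v$ and a new colour $P_0$, and give the vertices of $G_s$ a new colour $P_s$. Obtain $\psi$ from $\phi$ by restricting all variables to $P_0$ and replacing each literal $\dist(x,y)\bowtie\tau_s$, where ${\bowtie}\in\{\le,>\}$, by
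\[
\exists x'\exists y'\big(P_s(x')\wedge P_s(y')\wedge\dist(x,x')\le2\wedge\dist(y,y')\le2\wedge\dist(x',y')\bowtie1\big).
\]
The formula $\psi$ no longer depends on the values of the thresholds. Distances below $4$ between vertices of $G_s$ are the same in $G_s$ and $G^*$. A vertex of $G_s$ within $2+\delta/3$ of $v^*$ is within $\delta/3$ of $v_s$. So the displayed formula is equivalent to the original literal, and its $\delta/3$-relaxation implies the literal with threshold $(1\pm\delta)\tau_s$. We apply Theorem~\ref{thm:main} to $G^*$, $\psi$ and $\delta/3$, as Lemma~\ref{lem:star} allows.
\end{proof}

\section{Hardness}\label{sec:hard}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
We reduce from first-order model checking on ordinary graphs, which is AW$[*]$-complete~\cite{DFT}. Let $H$ be a graph on $[t]$ and let $\psi$ be a sentence. Compute $G\in\C$ together with an $(\alpha,r)$-model of $K_t^\bullet$. We may assume that $\alpha$ is rational. Let $h=\lceil4r/\alpha\rceil$ and $\delta=\alpha/4$.

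Choose a point $c_i\in A_i$ for each $i$, and colour it green and red. For each edge $ij$ of $H$, choose three consecutive paths of length at most $r$ that lead from $c_i$ to $c_j$ and lie in $A_i$, $A_{ij}$ and $A_j$, respectively. On each of them choose $h+1$ points, including the ends, at steps of length at most $\alpha/4$. Colour the points on the middle path blue and those on the other two paths red. Subdivide $G$ so that all coloured points are vertices.

Let $\theta_\tau(x,y)$ say that $x\ne y$ and that there is a sequence $x=x_0,\ldots,x_{3h}=y$ with consecutive distances at most $\tau$ in which $x_0,\ldots,x_h$ are red, $x_h,\ldots,x_{2h}$ are blue, and $x_{2h},\ldots,x_{3h}$ are red. If $\tau<\alpha$, then a red part of such a sequence stays in one set $A_i$, and the blue part stays in one set $A_{ij}$ with $ij\in E(H)$. Moreover, $A_{ij}$ meets no set $A_l$ other than $A_i$ and $A_j$. Hence, for every $\tau$ with $\alpha/4\le\tau<\alpha$, the formula $\theta_\tau(c_i,c_j)$ holds exactly if $ij\in E(H)$.

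Obtain $\phi$ from $\psi$ by restricting the quantifiers to green vertices, replacing adjacency by $\theta_{\alpha/2}$, and passing to negation normal form. The relaxation turns positive occurrences of $\theta_{\alpha/2}$ into $\theta_{3\alpha/4}$ and negative occurrences into $\theta_{\alpha/4}$. Therefore $H\models\psi$, $G\models\phi$ and $G\models\phi^\delta$ are all equivalent.
\end{proof}

\begin{corollary}\label{cor:dichotomy}
Let $\mathcal G$ be a class of graphs closed under topological minors, and let $\C$ consist of its members with arbitrary edge lengths. If $\mathcal G$ excludes a minor, then Theorems~\ref{thm:main} and~\ref{thm:scalefree} apply to $\C$. Otherwise the approximate model-checking problem on $\C$ is AW$[*]$-hard.
\end{corollary}

\begin{proof}
The first case is Example~\ref{ex:classes}(a). In the second case $\mathcal G$ contains all graphs of maximum degree $3$, because such a graph is a minor only if it is a topological minor. Replace each vertex of $K_t$ by a path of total length at most $1$, attach its incident edges to distinct vertices of this path, and give these edges length $3$. Cutting them into thirds yields a $(1,3)$-model of $K_t^\bullet$. So $\C$ is constructively somewhere dense.
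\end{proof}

\section{Conclusion}

We have shown that first-order logic with distances can be evaluated in almost linear time, up to an arbitrarily small error, on every nowhere dense class of metric graphs. The obstruction is the same as for ordinary graphs, with fat minors in place of minors, and the theorem for ordinary nowhere dense classes is the case of unit lengths.

Our results have three limitations. The lower bound assumes that the obstructions can be constructed efficiently. The dependence on the formula and on $\delta$ is very large, since it involves Ramsey's theorem and nested types. Finally, the algorithm needs the metric graph itself, because Splitter's balls are centred at intermediate vertices of paths. It remains open whether the theorem holds when only the distances between the quantified vertices are given. A positive answer would be a first step towards a metric counterpart of~\cite{DMT}, that is, a characterisation of all hereditary classes of finite metric spaces on which approximate model checking is tractable.

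\end{document}
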